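\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\iso}{ISO}
\DeclareMathOperator{\dis}{dist}
\DeclareMathOperator{\pin}{pinch}
\DeclareMathOperator{\Psl}{PSL}
\DeclareMathOperator{\Wh}{Wh}

\title{Optimal Pinching of Negatively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a complete $3$-manifold of pinched negative curvature need not be homotopy equivalent to a hyperbolic $3$-manifold. For each $a\ge1$ we construct a domain in $\Rr^3$ which has a complete metric with $-b^2\le K\le-1$ exactly when $b>a$. The obstruction lies in the fundamental group. The same method shows that in every dimension $d\ge4$ the optimal pinching constants of closed manifolds are dense in $[1,\infty)$. This fills in the range between the two families of examples of Gromov and Thurston.
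\end{abstract}

\section{Introduction}
Let $M=\widetilde M/\G$ be a connected Riemannian manifold of dimension $d\ge3$, with universal cover $\widetilde M$ and deck group $\G\subset\iso(\widetilde M)$. For $1\le b<\infty$ we call $M$ \emph{$b$-pinched} if it is complete and its sectional curvature satisfies $-b^2\le K\le-1$. Thus $1$-pinched means hyperbolic. The \emph{pinching constant} $\pin(M)$ of a smooth manifold is the infimum of the numbers $b^2$ for which it has a $b$-pinched metric.

A non-trivial element of $\G$ is \emph{loxodromic} if it translates a geodesic, and \emph{parabolic} otherwise. When $K\le-1$ and the injectivity radius is bounded below there are no parabolic elements, and $\G$ is \emph{purely loxodromic}.

Hou \cite{Hou} proved rigidity theorems for pinched $3$-manifolds of infinite volume by comparing $\G$ with an isomorphic discrete subgroup of $\Psl(2,\mathbb C)$. If $M$ is orientable and $\G$ is finitely generated, such a subgroup exists by the work of Thurston and Perelman. It is natural to ask whether it always exists, that is, whether pinched negative curvature gives any new $3$-manifolds at all. Our main theorem shows that it does, and that every increase of $b$ gives more.

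\begin{thm}[Main]\label{three}
For every $a\in[1,\infty]$ there is a connected open set $M_a\subset\Rr^3$ with the following properties.
\begin{itemize}
\item[\rm(I)] For each $b>a$ it has a $b$-pinched metric, and for $a=\infty$ it has a complete metric with $K\le-1$. These metrics have injectivity radius bounded below.
\item[\rm(II)] If a $b$-pinched $3$-manifold has fundamental group isomorphic to $\pi_1(M_a)$, then $b>a$.
\end{itemize}
In particular $\pin(M_a)=a^2$, and $M_a$ is not homotopy equivalent to a hyperbolic $3$-manifold.
\end{thm}

In higher dimensions a finite part of the construction is enough, and we obtain closed manifolds.

\begin{thm}\label{closed}
Let $d\ge4$ and $1\le a<b$. There is a closed $d$-manifold $M$ with the following properties.
\begin{itemize}
\item[\rm(I)] It has a $b$-pinched metric.
\item[\rm(II)] No $a$-pinched $d$-manifold has fundamental group isomorphic to $\pi_1(M)$.
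\end{itemize}
\end{thm}

\begin{cor}\label{dense}
For every $d\ge4$, the pinching constants of closed $d$-manifolds are dense in $[1,\infty)$.
\end{cor}

\begin{cor}\label{almost}
For every $\e>0$ the manifold $M_1$ has a complete metric with $|K+1|\le\e$, with $K\to-1$ at infinity, and with injectivity radius bounded below. It has no complete Einstein metric.
\end{cor}

These results extend earlier work on both closed and open manifolds.

For closed manifolds, Gromov and Thurston \cite{GT} found two families of examples in each dimension $d\ge4$. Those in the first have pinching constants tending to $1$ but no hyperbolic metric. Those in the second have arbitrarily large pinching constants. Both statements are cases of Theorem \ref{closed}. Closed complex hyperbolic manifolds of complex dimension at least $2$ have pinching constant $4$ \cite{Her,YZ}, and we know of no value other than $1$ and $4$ which has been determined. There are only countably many closed manifolds, so they cannot realize every value.

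For open manifolds, Belegradek and Kapovitch \cite{BK} showed that a pinched manifold with $k$-step nilpotent fundamental group has pinching constant $k^2$. Pansu \cite{Pa1,Pa2} bounded the pinching of metrics in a given quasi-isometry class. In Theorem \ref{three} only the group is given. In dimension $3$, Cremaschi \cite{Cr} constructed a manifold which is not homotopy equivalent to a hyperbolic one, although its group has no divisible subgroup and its covers with finitely generated group are hyperbolizable. To our knowledge, no such example of pinched negative curvature was known.

Both theorems rest on one inequality. In $\S2$ we fix a Kleinian group $H$, a parabolic element $t\in H$, and subgroups $H_n$ of index $n$ with $t^n\in H_n$. One should picture $H_n$ as a closed chain of $n$ rigid blocks. A \emph{ring of length $n$ on $\g\in\G$} is a subgroup of $\G$, together with an isomorphism from $H_n$ onto it which takes $t^n$ to $\g$. Rings on $\g$ are \emph{independent} if any two of them intersect in $\gen\g$.

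\begin{thm}\label{count}
Let $\widetilde M/\G$ be a $b$-pinched $d$-manifold, and let $\g\in\G$ be loxodromic with translation length $\ell$. If there are $m$ independent rings on $\g$, each of length at most $n$, then
\[ m\le C\,(1+n/\ell)^{(d-2)b}, \]
where $C$ depends only on $d$ and $b$.
\end{thm}

The proof is a discrete form of Pansu's modulus estimate \cite{Pa1}. The exponent is sharp, because the homogeneous metric $ds^2+e^{2s}dx^2+e^{2bs}|dy|^2$ has room for that many rings. We insert long pieces of this metric by slow warping, as in \cite{GT}, and we attach the rings along a common binding, as for the books of $I$-bundles in \cite{AC}. To close up the manifolds in Theorem \ref{closed} we use Ontaneda's Riemannian hyperbolization \cite{On}.

Section $2$ constructs the rings and explains how to graft them into a manifold. Section $3$ studies how rings act on $\widetilde M$ and proves Theorem \ref{count}. The metrics are built in Section $4$, and Section $5$ shows that their pinching cannot be improved.

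\section{Topological Rings}
We shall use the following construction of Stallings, Epstein and Waldhausen twice.

\begin{prop}[see {\cite[Proposition 2.3.1]{CS}}]\label{dual}
Let $Q$ be a compact orientable irreducible $3$-manifold. Suppose $\pi_1(Q)$ acts on a simplicial tree without inversions and without a global fixed point. Then $Q$ contains a non-empty, two-sided, $\pi_1$-injective, properly embedded surface $\Sigma$, with no spherical or boundary parallel component, such that the group of each component of $\Sigma$ fixes an edge and the group of each component of $Q\setminus\Sigma$ fixes a vertex. If $\alpha\subset\partial Q$ is a simple closed curve whose group fixes a vertex, then $\Sigma$ can be chosen disjoint from $\alpha$.
\end{prop}

\begin{prop}\label{block}
There are a torsion-free geometrically finite group $H\subset\Psl(2,\mathbb C)$, a homomorphism $\phi:H\to\Zz$, an element $t\in H$ and a subgroup $G\subset\ker\phi$ such that:
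\begin{itemize}
\item[\rm(a)] $\phi(t)=1$, and the maximal parabolic subgroups of $H$ are the conjugates of $\gen t$;
\item[\rm(b)] $G$ is finitely presented and one-ended, and does not split over a virtually nilpotent subgroup;
\item[\rm(c)] $G\cap tGt^{-1}$ contains a free group $\gen{g_1,g_2}$ of rank two.
\end{itemize}
\end{prop}

\begin{proof}
Take four disjoint proper arcs in $D^2\times[0,1]$. Two of them join $D^2\times0$ to the side $\partial D^2\times[0,1]$, the other two join $D^2\times1$ to the side, and the endpoints on the two discs match. By Myers' theorem \cite{My} we can choose the arcs so that their exterior $B$ is irreducible, has incompressible boundary, and contains no essential annulus or torus. The two discs meet $B$ in pairs of pants $F_0,F_1$, and the rest of $\partial B$ is a sphere with six holes. So $F_0$ and $F_1$ are $\pi_1$-injective in $B$.

Glue $F_1$ to $F_0$. This gives an irreducible manifold $B_1\subset D^2\times S^1$, with boundary of genus three, which contains an incompressible pair of pants $F$.

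We claim that $B_1$ contains no incompressible torus. Such a torus cannot lie in $B$. If it meets $F$ minimally, then $F$ cuts it into incompressible annuli in $B$. Each of these is parallel to an annulus in $\partial B$ with boundary in $F_0\cup F_1$. That annulus cannot contain the six-holed sphere, so it lies in $F_0\cup F_1$. This contradicts minimality and proves the claim.

By Thurston's hyperbolization theorem \cite{Mo}, the group $H=\pi_1(B_1)$ is isomorphic to a convex-cocompact Kleinian group. Hence its virtually nilpotent subgroups are cyclic, and its maximal cyclic subgroups are malnormal.

Let $t$ be a curve $\{p\}\times S^1$, $p\in\partial D^2$, which misses the holes, and let $\phi$ be the intersection number with $F$. Since $\phi(t)=1$, the subgroup $\gen t$ is maximal cyclic. So $B_1$, with an annular neighborhood of $t$ in $\partial B_1$, is a pared manifold. The pared form of the hyperbolization theorem \cite{Mo} realizes $H$ as a geometrically finite group satisfying (a).

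Put $G=\pi_1(B)$. Then $H$ is the HNN extension of $G$ over $\pi_1(F)$ with stable letter $t$, which gives (c). By Proposition \ref{dual}, a splitting of $G$ over a trivial or cyclic group would give an essential disc or annulus in $B$. This proves (b).
\end{proof}

Set $H_n=\phi^{-1}(n\Zz)$. This group contains $t^n$ and all the \emph{blocks}
\[ G_i=t^iGt^{-i},\qquad i\in\Zz. \]

Use coordinates $(x,y,h)\in\Rr\times\Rr^{d-2}\times(0,\infty)$ on the upper half-space $\Hh^d$, and put $\varrho=(|y|^2+h^2)^{1/2}$. Extend the action of $H$ from $\Hh^3$ to $\Hh^d$, normalized so that $t$ is the translation $x\mapsto x+1$. By geometrical finiteness there is $R>0$ such that the region $\{\varrho\ge R\}$ is disjoint from its images under $H\setminus\gen t$, see \cite{Bo1}. Define
\[ P_n=(\Hh^d/H_n)\setminus\bigl(\{\varrho>R\}/\gen{t^n}\bigr). \]
Since $H=H_n\gen t$, this is an $n$-fold cover of $P_1$. It becomes compact when its ideal boundary is added.

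\begin{defn}
A \emph{slot of length $n$} in a Riemannian $d$-manifold $V$ is a closed subset with a Riemannian isometry onto $\{\varrho\le2R\}/\gen{t^n}$. Its \emph{class} is the element of $\pi_1(V)$, defined up to conjugacy, which corresponds to $t^n$. To \emph{graft} along the slot is to remove $\{\varrho<R\}/\gen{t^n}$ and glue in $P_n$ along $\{\varrho=R\}/\gen{t^n}$.
\end{defn}

\begin{lem}\label{graft}
Let $V$ be complete and negatively curved. Let $M$ be obtained by grafting along a locally finite family of disjoint slots, of lengths $n_j$ and non-trivial classes $\g_j$.
\begin{itemize}
\item[\rm(a)] $M$ is a complete Riemannian manifold, and it is hyperbolic on the grafted pieces.
\item[\rm(b)] $\pi_1(M)$ is the amalgam of $\pi_1(V)$ with the groups $H_{n_j}$ along $\g_j=t^{n_j}$. In particular, slots of the same class $\g$ give independent rings on $\g$.
\item[\rm(c)] If $d=3$, then $M$ is homeomorphic to an open subset of $V$. If moreover the injectivity radius of $V$ is bounded below, then so is that of $M$.
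\end{itemize}
\end{lem}

\begin{proof}
The metrics of $V$ and $\Hh^d/H_n$ agree on $\{R\le\varrho\le2R\}/\gen{t^n}$, and $\log\varrho$ is $1$-Lipschitz. So each ball of radius $1/3$ in $M$ is a copy of a ball in $V$, or of a ball in some $\Hh^d/H_n$ centered outside $\{\varrho>2R\}/\gen{t^n}$. This gives (a).

The parts removed from $V$ and from $\Hh^d/H_n$ are products of a half-line with the gluing hypersurface $S^1\times\Rr^{d-2}$. So (b) follows from van Kampen's theorem.

Let $d=3$. The injectivity radius of $\Hh^3/H$ is bounded below outside $\{\varrho>2R\}/\gen t$. The same bound holds in the covers, and the statement on injectivity radii follows from the description of balls above.

Finally, let $B_n\subset D^2\times S^1$ be the $n$-fold cyclic cover of $B_1$, and let $A_n\subset\partial B_n$ be an open annulus about the longitude $t^n$. Then $P_n$ is homeomorphic to $\operatorname{int}B_n\cup A_n$. This is an open subset of
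\[ \operatorname{int}(D^2\times S^1)\cup A_n\;\cong\;A_n\times[0,1)\;\cong\;\{\varrho\le R\}/\gen{t^n}. \]
Every homeomorphism of $A_n$ extends over the product. So $P_n$ embeds in the part of the slot which it replaces, by the identity on the gluing annulus.
\end{proof}

\section{$\G$-action}
In this section $\widetilde M/\G$ is a $b$-pinched $d$-manifold, and $S_\infty$ is the ideal boundary of $\widetilde M$. Constants depend only on $d$ and $b$, unless we say otherwise.

By the Margulis Lemma there is a constant $\e_0>0$ such that the elements of $\G$ which move a given point less than $\e_0$ generate a virtually nilpotent group. The non-trivial elements of a virtually nilpotent subgroup all have the same fixed set in $S_\infty$, which consists of one or two points. Conversely, the stabilizer in $\G$ of such a set is virtually nilpotent. See \cite{BGS,Bo2}.

The next result extends Thurston's compactness theorem \cite{Th} to variable curvature. It rests on the work of Bestvina, Paulin and Rips on real trees.

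\begin{prop}[see {\cite[\S2]{Be1}}]\label{compact}
Let $G$ be a finitely presented group which is not virtually nilpotent and does not split over a virtually nilpotent subgroup. Let $\mathcal S\subset G$ be finite. There is $A=A(G,\mathcal S,d,b)$ such that, for every free discrete isometric action of $G$ on a simply connected $b$-pinched $d$-manifold, some point is moved at most $A$ by every element of $\mathcal S$.
\end{prop}

\begin{lem}\label{pin}
For each $A$ there is $C=C(A,d,b)$ with the following property. Suppose that $k_1,k_2\in\G$ generate a free group of rank two, and that both move $p\in\widetilde M$ at most $A$. Then:
\begin{itemize}
\item[\rm(a)] at most $C$ elements of $\G$ move $p$ at most $A$;
\item[\rm(b)] if $k_1,k_2$ also move $q$ at most $A$, then $\dis(p,q)\le C$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Each such element $k$ gives a triple $(kp,kk_1p,kk_2p)$ of points in the closed ball of radius $2A$ about $p$. This ball is covered by a bounded number of sets of diameter less than $\e_0$. If there are too many elements $k$, two of the triples lie in the same sets. Then some $g\ne1$ moves each of $p$, $k_1p$, $k_2p$ less than $\e_0$. Hence $g$, $k_1^{-1}gk_1$ and $k_2^{-1}gk_2$ have the same fixed set in $S_\infty$. The free group $\gen{k_1,k_2}$ preserves this set, which is impossible.

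(b) Let $\sigma:[0,L]\to\widetilde M$ be the geodesic from $p$ to $q$, with $L$ large. The corresponding endpoints of $\sigma$ and $k_i\sigma$ are at most $A$ apart. By comparison with $\Hh^2$ there are $C'=C'(A)$ and numbers $|\tau_i|\le C'$ such that
\[ \dis\bigl(k_i^{\pm1}\sigma(u),\sigma(u\pm\tau_i)\bigr)\le C'e^{-L/4},\qquad L/4\le u\le3L/4. \]
So the commutators $[k_1,k_2]$ and $[k_1^{-1},k_2]$ move $\sigma(L/2)$ at most $4C'e^{-L/4}$. They generate a non-abelian free group, so this number is at least $\e_0$. This bounds $L$.
\end{proof}

In the next lemma we identify a ring with $H_n$. The point is that the constant does not depend on $n$.

\begin{lem}\label{chain}
There is a constant $A$ such that every ring of length $n$ on an element $\g\in\G$ has a \emph{chain}: a sequence $z_i\in\widetilM$, $i\in\Zz$, such that
\[ z_{i+n}=\g z_i,\qquad\dis(z_i,z_{i+1})\le A, \]
and $z_i$ is moved at most $A$ by the elements $t^ig_1t^{-i}$ and $t^ig_2t^{-i}$ of the ring.
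\end{lem}

\begin{proof}
Let $\mathcal S=\{g_1,g_2,t^{-1}g_1t,t^{-1}g_2t\}\subset G$. For $0\le i<n$, Proposition \ref{compact} applied to the block $G_i$ gives a point $z_i$ which $t^i\mathcal St^{-i}$ moves a bounded distance. Put $z_{i+n}=\g z_i$. Then this holds for all $i$. Both $z_i$ and $z_{i+1}$ are moved a bounded distance by $t^ig_1t^{-i}$ and $t^ig_2t^{-i}$, so Lemma \ref{pin}(b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Parametrize the axis of $\g$ by arclength. Let $\pi:\widetilde M\to\Rr$ be the nearest point projection to the axis, and let $r$ be the distance to it. Then $\pi\circ\g=\pi+\ell$, and $K\le-1$ gives
\[ |\nabla\pi|\le1/\cosh r\le2e^{-r}. \]
Choose a chain for each ring and put
\[ T=A+\log(1+4An/\ell). \]
Call a segment $[z_i,z_{i+1}]$ \emph{shallow} if $r(z_i)\le T$. Any other segment projects to an interval of length at most $2Ae^{A-T}\le\ell/(2n)$.

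The projections of the segments of one chain cover $\Rr$, and there are at most $n$ segments in a period. So the projections of its shallow segments form an $\ell$-periodic set which has measure at least $\ell/2$ in $[0,\ell]$. Averaging over $[0,\ell]$, we find $\tau$ such that at least $m/2$ of the chains have a shallow segment meeting $\pi^{-1}(\tau)$. Each of these chains has a point within distance $A$ of
\[ W=\pi^{-1}(\tau)\cap\{r\le T+A\}. \]

The set $W$ is a union of geodesic segments from one point, whose directions form a sphere $S^{d-2}$. For each integer $1\le k\le T+A+1$ take an $e^{-bk}$-net in this sphere, and mark the points at distance $k$ in those directions. Since $K\ge-b^2$, Rauch's theorem shows that every point of $W$ is within distance $2$ of a marked point. The number of marked points is at most $C_1e^{(d-2)bT}$.

Suppose a marked point $p$ is within $A+2$ of a point $z_i$ of some chain. Then the elements $t^ig_1t^{-i}$ and $t^ig_2t^{-i}$ of that ring move $p$ at most $3A+4$. They are non-trivial and lie in $\ker\phi$, so they are not in $\gen\g$. By independence, different rings give different elements. By Lemma \ref{pin}(a), at most $C_2$ chains come within $A+2$ of $p$. Therefore $m/2\le C_1C_2e^{(d-2)bT}$.
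\end{proof}

For Theorem \ref{closed} we also need an element whose translation length cannot be small.

\begin{lem}\label{long}
Let $\mathbb F$ be the free group of rank two. There is a finite set $\mathcal W(d,b)\subset\mathbb F\setminus\{1\}$ such that, whenever $\mathbb F$ embeds in $\G$, some element of $\mathcal W(d,b)$ has translation length at least $1$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.4]{BF} there is a universal constant $A_0$ with the following property. If $\mathcal S$ is a finite set of isometries of a CAT$(-1)$ space, and all elements of $\mathcal S\cup\mathcal S^2$ have translation length less than $1$, then $\mathcal S$ moves some point at most $A_0$. Let $\mathcal S$ be the ball of radius $k$ in $\mathbb F$. By Lemma \ref{pin}(a), there is no such point once $k$ is large in terms of $d$ and $b$. So we may take $\mathcal W(d,b)=\mathcal S^2\setminus\{1\}$.
\end{proof}

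\section{Part I of Theorems \ref{three} and \ref{closed}}
Fix a smooth function $\chi:\Rr\to[0,1]$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$, and $0\le\chi'\le2$.

\medskip
\noindent{\bf Three Manifolds}\\
For $j\ge1$ define the non-decreasing sequence
\begin{equation}\label{nj}
n_j=\Bigl\lceil\Bigl(\frac{j}{\log(j+2)}\Bigr)^{1/a}\Bigr\rceil\quad(a<\infty),\qquad n_j=\lceil\log(j+2)\rceil\quad(a=\infty).
\end{equation}
We shall graft rings of these lengths into an open solid torus, along curves which wind three times around it.

Let $0<\e<1/4$. Let $\nu:\Rr\to(0,1]$ be a smooth function with $\nu=1$ on $(-\infty,0]$ and $|\nu'|\le\e$. Put $\Phi(s)=\exp\int_0^s\nu^{-1}$.

\begin{prop}\label{torus}
Suppose that
\begin{equation}\label{sum}
\sum_j\Phi(\log n_j-1/\e)^{-1}<\infty.
\end{equation}
Then the open solid torus has a complete metric with
\[ -(1+3\e)\sup\nu^{-2}\le K\le-(1-3\e), \]
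in which the core $c$ is a closed geodesic, and which contains a locally finite family of disjoint slots of lengths $n_j$ and class $c^3$. The homeomorphism type of the grafted manifold does not depend on $\e$ or $\nu$.
\end{prop}

\begin{proof}
On a circle $\Rr/Y\Zz$ choose disjoint closed intervals $I_1,I_2,\dots$, in this order, with
\[ |I_j|=3\,\Phi(\log n_j-1/\e)^{-1}, \]
converging to a point $y_*$ which lies in none of them. By (\ref{sum}) this is possible for all large $Y$. Let $\sigma$ be a smooth function on the complement of $y_*$ which equals $\log n_j$ on $I_j$ and tends to $+\infty$ at $y_*$. Define
\[ \mu(s,y)=1-(1-\nu(s))\,\chi\bigl(\e(\sigma(y)-s)\bigr),\qquad f(s,y)=\exp\int_0^s\frac{du}{\mu(u,y)}. \]
Near each point $(s,y_*)$ we have $\mu=\nu$, so $\mu$ and $f$ extend smoothly. Also $\nu\le\mu\le1$ and $|\mu_s|\le3\e$. With $x\in\Rr/(2R)^{-1}\Zz$, consider the metric
\begin{equation}\label{metric}
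ds^2+e^{2s}dx^2+f(s,y)^2dy^2.
\end{equation}

\emph{Curvature.} This is a warped product over the surface $ds^2+f^2dy^2$, with warping function $e^s$. The eigenvalues of its curvature operator are the Gauss curvature of the surface and the two eigenvalues of $-e^{-s}\nabla^2e^s$. These are
\begin{equation}\label{curv}
-\frac{f_{ss}}f=-\frac{1-\mu_s}{\mu^2},\qquad-1,\qquad-\frac{f_s}f=-\frac1\mu.
\end{equation}
No derivative in $y$ occurs, and the required bounds follow.

\emph{The core.} For $s\le0$ the metric (\ref{metric}) is a hyperbolic cusp. We fill it along the slope $\g c^{-3}$, where $\g$ is the $x$-circle and $c$ is the $y$-circle. On the flat torus $s=0$ this slope has length $l\ge3Y$. Write the flat metric as $dp^2+dq^2$, with $\partial_p$ along the slope, and put $e^{s_*}=\pi/l$. On $s_*\le s\le0$ use the metric
\[ ds^2+w_-^2dp^2+w_+^2dq^2,\qquad w_\pm=e^s\bigl(1\pm\chi(-s)e^{2s_*-2s}\bigr). \]
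For $s\le-1$ we have $w_-=2e^{s_*}\sinh(s-s_*)$ and $w_+=2e^{s_*}\cosh(s-s_*)$. This is a smooth hyperbolic tube about a closed geodesic in the class $c$. On $[-1,0]$ the curvature tends uniformly to $-1$ as $Y\to\infty$. So for large $Y$ we get a solid torus with the stated bounds. It is complete, since $s$ is proper and $1$-Lipschitz.

\emph{The slots.} On the set $\{s\ge\log n_j,\ y\in I_j\}$ we have $\mu=1$. Introduce there the coordinates
\[ h=2Rn_je^{-s},\qquad x'=2Rn_jx,\qquad y'=2R\int f(\log n_j,y)\,dy. \]
The metric becomes $(dx'^2+dy'^2+dh^2)/h^2$, with $0<h\le2R$ and $x'\in\Rr/n_j\Zz$. For $y\in I_j$ and $s\le\log n_j-1/\e$ we have $\mu=\nu$. Hence $f(\log n_j,y)\ge\Phi(\log n_j-1/\e)$, and $y'$ ranges over an interval of length at least $6R$. Centering this interval at $0$, we find a slot of length $n_j$ and class $\g=c^3$. The slots are disjoint, and they are locally finite because $n_j\to\infty$.

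\emph{The homeomorphism type.} The coordinates $h$ and $x'$ involve no choices. Given two sets of choices, take an orientation preserving homeomorphism between the $y$-circles which matches the coordinates $y'$ on each interval $\{|y'|\le2R\}\subset I_j$. Its product with the identity in $(s,x)$ is a homeomorphism of the regions $s\ge0$ which is an isometry on each slot. It preserves the filling slope, so it extends to the solid tori. It therefore induces a homeomorphism of the grafted manifolds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}, part I]
Let $a<\beta<b$. Choose $\nu\ge1/\beta$ with $\nu(s)=1/\beta$ for large $s$. Then $\Phi(s)$ is eventually a constant multiple of $e^{\beta s}$, and (\ref{sum}) holds because $\sum n_j^{-\beta}<\infty$.

If $a=\infty$, choose $\nu(s)=e^{-2s}$ for large $s$. The terms of (\ref{sum}) are then $O(\exp(-\delta n_j^2))$ for some $\delta>0$, and again the sum converges.

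Let $M_a$ be the grafted manifold. By Proposition \ref{torus} its homeomorphism type, and hence its diffeomorphism type, depends only on $a$. Every geodesic loop in the solid torus is at least as long as the core. So by Lemma \ref{graft}, $M_a$ is complete, has injectivity radius bounded below, and is homeomorphic to an open subset of a solid torus in $\Rr^3$. Multiplying the metric by $1-3\e$ gives $K\le-1$. If $a<\infty$ and $\e$ is small, it also gives $K\ge-b^2$.
\end{proof}

\noindent{\bf Closed Manifolds}\\
Consider a metric $ds^2+g_s$, and let $U=\frac12g_s^{-1}\partial_sg_s$ be the shape operator of the level sets. The Riccati, Gauss and Codazzi equations give the following estimate. If the eigenvalues of $U$ lie in $[1-\eta,\beta+\eta]$, where $\eta<1/2$, and if $\partial_sU$, $\nabla^{g_s}U$ and the curvature of $g_s$ have norm at most $\eta$, then
\begin{equation}\label{slow}
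-\beta^2-C\eta\le K\le-1+C\eta,\qquad C=C(d,\beta).
\end{equation}
Indeed, up to an error $C\eta$ the curvature operator is diagonal, with entries $-u_i^2$ and $-u_iu_j$, where the $u_i$ are the eigenvalues of $U$.

A metric on the interior of a compact manifold with boundary $N$ is \emph{asymptotically hyperbolic} if it equals $\rho^{-2}\bar g$, where $\rho$ is a defining function for $N$, the metric $\bar g$ is smooth up to $N$, and $|d\rho|_{\bar g}=1$ on $N$.

\begin{lem}\label{collar}
Let $g$ be asymptotically hyperbolic, let $k$ be any metric on $N$, and let $\e>0$. Then $g$ can be changed in a collar of $N$ so that $|K+1|\le\e$ on the collar, and so that the metric is $ds^2+e^{2s}k$ for all large $s$.
\end{lem}

\begin{proof}
Near $N$ we can write $g=ds^2+e^{2s}k_s$, where $k_s$ is a smooth function of $e^{-s}$ up to $e^{-s}=0$, see \cite[\S5]{GL}. Replace $k_s$ by $k_s+\chi(s/L-1)(k-k_s)$. For $s\ge L$ these metrics stay in a fixed compact family, and their first two derivatives in $s$ are $O(1/L)$. So (\ref{slow}) applies with $\beta=1$, and $\eta\to0$ as $L\to\infty$.
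\end{proof}

\begin{prop}\label{handle}
Let $d\ge4$, $\beta>1$ and $0<\e<1$, and let $\mathcal W\subset\mathbb F\setminus\{1\}$ be finite. There is $\delta>0$ such that, for all large $n$, there is an asymptotically hyperbolic $d$-manifold $V_n$ with $\pi_1(V_n)=\mathbb F$ and
\[ -\beta^2-\e\le K\le-1+\e, \]
which contains at least $\delta n^{(d-2)\beta}$ slots of length $n$ and class $w$ for each $w\in\mathcal W$. All these slots are disjoint.
\end{prop}

\begin{proof}
Start with an orientable Schottky manifold $\Hh^d/\mathbb F$. Its boundary $N_0$ is the connected sum of two copies of $S^1\times S^{d-2}$, and $\pi_1(N_0)=\mathbb F$. Since $\dim N_0\ge3$, the elements of $\mathcal W$ are represented by disjoint simple closed curves in $N_0$. This is the step which fails for $d=3$.

Choose a metric $k$ on $N_0$ in which these curves have disjoint tubular neighborhoods isometric to the product of the circle $\Rr/(2R)^{-1}\Zz$ with the ball $\{|y|\le2\}\subset\Rr^{d-2}$. By Lemma \ref{collar} we may assume that $|K+1|\le\e$, and that the metric is $ds^2+e^{2s}k$ for large $s$.

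Let $\psi(y)\in[0,1]$ be smooth, equal to $1$ for $|y|\le1$ and to $0$ near $|y|=2$. For large $L$ put
\[ \theta(s)=(\beta-1)\int_0^s\chi(u/L-1)\,\chi\bigl((\log n-u)/L\bigr)\,du. \]
Over each tubular neighborhood, and for $s\ge L$, replace $e^{2s}k$ by
\[ g_s=e^{2s}\bigl(dx^2+e^{2\theta(s)\psi(y)}|dy|^2\bigr). \]
The eigenvalues of $U$ are $1$ and $1+\theta'\psi\in[1,\beta]$. We have $\partial_sU=O(1/L)$. Since $g_s$ is the product of a circle with a conformally flat metric, and $0\le\theta\le\beta s$, we also have $\nabla^{g_s}U=O(e^{-s})$, and the curvature of $g_s$ is $O(s^2e^{-2s})$. These estimates are uniform in $n$. By (\ref{slow}) we can fix $L$, independently of $n$, so that the curvature bounds hold.

For $s\ge\log n$ the function $\theta$ is a constant $\theta_n\ge(\beta-1)(\log n-3L)$. So the metric is asymptotically hyperbolic. On $\{s\ge\log n,\ |y|\le1\}$ it is the upper half-space metric in the coordinates
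\[ h=2Rne^{-s}\in(0,2R],\qquad x'=2Rnx\in\Rr/n\Zz,\qquad y'=2Rne^{\theta_n}y. \]
Here $y'$ ranges over a ball in $\Rr^{d-2}$ whose radius is at least a constant times $n^\beta$. That ball contains at least $\delta n^{(d-2)\beta}$ disjoint closed balls of radius $2R$, and each of them gives a slot.
\end{proof}

The following theorem is the form of Riemannian hyperbolization which Ontaneda establishes in \cite[\S8.5 and the proof of Theorem A]{On}; see also \cite{Be2}. He applies it to almost flat $N$. That hypothesis serves there only to provide a cusp to attach and to give $\Wh(\pi_1N)=0$.

\begin{thm}[Ontaneda]\label{cap}
Let $(N,k)$ be a closed connected Riemannian $(d-1)$-manifold which bounds a compact smooth manifold. If $d\ge6$, assume that the Whitehead group $\Wh(\pi_1N)$ vanishes. For every $\e>0$ there are arbitrarily large numbers $s_1$ with the following property. There is a compact Riemannian $d$-manifold with $|K+1|\le\e$ whose boundary has a collar isometric to $([s_1,s_1+1]\times N,\ ds^2+e^{2s}k)$, the boundary being $s=s_1$.
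\end{thm}

\begin{proof}[Proof of Theorem \ref{closed}, part I]
Fix $\beta\in(a,b)$ and $0<\e<1$ with $(\beta^2+\e)/(1-\e)\le b^2$. Apply Proposition \ref{handle} to the set $\mathcal W=\mathcal W(d,a)$ of Lemma \ref{long}, and graft along all the slots. We obtain a manifold $V_n'$ with $-\beta^2-\e\le K\le-1+\e$. Let $\G_n$ be its fundamental group. The gluing maps extend smoothly to the ideal boundaries, so $V_n'$ is asymptotically hyperbolic. Let $N$ be its boundary. By Lemma \ref{collar} we may assume that the metric is $ds^2+e^{2s}k$ for large $s$. The sets $\{s\le s_1\}$ are then compact with convex boundary, so $\G_n$ is torsion-free and word hyperbolic.

We check the hypotheses of Theorem \ref{cap}. The manifold $N$ is obtained from $N_0$ by replacing tubes $S^1\times D^{d-2}$ with copies of the ideal boundary of $P_n$. That ideal boundary is $\Omega/H_n$ with a product end removed, where $\Omega\subset S^{d-1}$ is the domain of discontinuity of $H$. The complement of $\Omega$ is a proper closed subset of a round $S^2$. So $\Omega$ is connected, and hence so is $N$. If $d\ge6$, general position shows that $\Omega$ is simply connected and that removing the tubes does not change $\pi_1(N_0)$. Van Kampen's theorem then gives $\pi_1(N)\cong\G_n$. The Whitehead group of a torsion-free hyperbolic group vanishes \cite{BLR}.

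Now cut $V_n'$ at a large level $s=s_1$ and attach the manifold of Theorem \ref{cap}. After multiplying the metric by $1-\e$, we have a closed $b$-pinched manifold $M(n)$. The part $\{s\le s_1\}$ has convex boundary, so $\G_n$ injects into $\pi_1(M(n))$. We take $M=M(n)$, for a large $n$ to be chosen in $\S5$.
\end{proof}

\section{Part II of Theorems \ref{three} and \ref{closed}}
By Lemma \ref{graft}, $\pi_1(M_a)$ is the amalgam of $\gen c$ with the groups $H_{n_j}$ along $c^3=t^{n_j}$. By part I it has a discrete, purely loxodromic action in curvature $K\le-1$, so its virtually nilpotent subgroups are cyclic. To apply Theorem \ref{count} we must know that $c$ stays loxodromic in every other action. This is the reason for attaching the rings along $c^3$.

\begin{lem}\label{lox}
Let $\widetilde M/\G$ be a $b$-pinched $3$-manifold with $\G\cong\pi_1(M_a)$. Then $c$ is loxodromic.
\end{lem}

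\begin{proof}
The subgroup $\gen c*_{c^3=t^{n_1}}H_{n_1}$ of $\G$ acts on its Bass--Serre tree. Let $v$ be the vertex with stabilizer $\gen c$. Let $\G_0$ be the subgroup of this amalgam, of index at most two, which preserves the orientation of $\widetilde M$. Let $c_0\in\{c,c^2\}$ generate $\gen c\cap\G_0$. Then $c_0$ permutes the three edges at $v$ cyclically. So it fixes no edge, and no vertex other than $v$.

Suppose $c$ is parabolic, with fixed point $\xi$. The quotient of a horosphere about $\xi$ by $\gen{c_0}$ is an open annulus. Take a simple closed curve representing $c_0$ in this annulus, and flow it towards $\xi$. It sweeps out a copy of $S^1\times[0,\infty)$ in $\widetilde M/\gen{c_0}$, in which the lengths of the circles tend to zero. We may assume that they are all less than $\e_0$.

If $g\in\G_0$ takes one point of the lift of this half-open annulus to another, then $c_0$ and $gc_0g^{-1}$ generate a virtually nilpotent group, so they commute. Hence $gv=v$ and $g\in\gen{c_0}$. Thus the half-open annulus embeds in $\widetilde M/\G_0$. The embedding is proper, since the injectivity radius tends to zero along it.

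Remove an open regular neighborhood of this annulus. What remains is an irreducible manifold with fundamental group $\G_0$, whose boundary contains a simple closed curve $\alpha$ representing $c_0$. Since $\G_0$ is finitely generated, the relative core theorem \cite{Mc} gives a compact, orientable, irreducible submanifold $Q$ with $\pi_1(Q)=\G_0$ and $\alpha\subset\partial Q$.

Apply Proposition \ref{dual} to get a surface $\Sigma\subset Q$ disjoint from $\alpha$. The edge groups are cyclic, so $\Sigma$ consists of discs and annuli. Cut $Q$ along $\Sigma$, and let $Q'$ be the piece containing $\alpha$. Its group contains $c_0$ and fixes a vertex, which must be $v$. So $\pi_1(Q')=\gen{c_0}$, and $Q'$ is a solid torus with longitude $\alpha$. An annulus of $\Sigma$ in $\partial Q'$ would be essential in this torus and disjoint from $\alpha$, hence parallel to $\alpha$. Then $c_0$ would fix an edge. So $Q'$ is cut off by discs alone.

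It follows that $\G_0$ acts on a tree with trivial edge stabilizers, in which some vertex $v'$ has stabilizer $\gen{c_0}$. Each block $G_i$ of $H_{n_1}$ meets $\G_0$ in a one-ended group, which fixes a unique vertex of this tree. Consecutive ones have infinite intersection, so they all fix the same vertex $v''$. The element $c^6=t^{2n_1}$ lies in $\G_0$ and permutes these groups by conjugation, so it fixes $v''$. It also fixes $v'$. Hence $v''=v'$, and $G_0\cap\G_0$ is cyclic. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}, part II]
Let $\widetilde M/\G$ be a $b$-pinched $3$-manifold with $\G\cong\pi_1(M_a)$. By Lemma \ref{lox}, $c^3$ has translation length $\ell>0$. For each $j$ there are $j$ independent rings on $c^3$ of length at most $n_j$. Theorem \ref{count} gives
\[ j\le C(1+n_j/\ell)^b\qquad\text{for all }j. \]
If $b\le a$, then the right side is $o(j)$ by (\ref{nj}). Hence $b>a$.
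\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}, part II]
Suppose $\pi_1(M(n))$ is the fundamental group of an $a$-pinched $d$-manifold. It contains $\G_n$, and hence $\mathbb F$. By Lemma \ref{long}, some $w\in\mathcal W(d,a)$ has translation length at least $1$. There are at least $\delta n^{(d-2)\beta}$ independent rings of length $n$ on $w$. Theorem \ref{count} gives
\[ \delta n^{(d-2)\beta}\le C(1+n)^{(d-2)a}, \]
where $\delta$ and $C$ do not depend on $n$. Since $\beta>a$, this fails for large $n$.
\end{proof}

\begin{rem}
The last argument uses only the subgroup $\G_n$. So Theorem \ref{cap} is needed only to make the examples closed. Without it, the conclusions of Theorem \ref{closed} hold for the convex-cocompact manifolds $V_n'$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{dense}]
The manifold of Theorem \ref{closed} has $a^2\le\pin(M)\le b^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{almost}]
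Take $a=1$ in Proposition \ref{torus}, with $\nu\ge1-\e$ and $\nu(s)^{-1}=1+3/s$ for large $s$. Then $\Phi(s)$ is eventually a constant multiple of $s^3e^s$. The terms of (\ref{sum}) are $O(j^{-1}\log^{-2}j)$, so the sum converges. The grafted metric on $M_1$ has $|K+1|=O(\e)$ and injectivity radius bounded below. As $s\to\infty$ we have $\mu\to1$ and $\mu_s\to0$ uniformly, so $K\to-1$ at infinity by (\ref{curv}).

An Einstein metric in dimension three has constant curvature. Since $\pi_1(M_1)$ contains a non-abelian free group, a complete one would be hyperbolic up to scale. Theorem \ref{three} excludes this.
\end{proof}

\end{document}
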